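\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\res}{{\upharpoonright}}

\begin{document}

\title{Minimal degrees for Turing machines with long tapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Turing machines with an admissible ordinal $\alpha$ as tape length and time bound compute the $\alpha$-recursive sets.
A problem from the early 1970s asks whether there is a minimal $\alpha$-degree for every such $\alpha$. Its standard test case is $\alpha=\aleph_\omega$ in $L$.

We give a negative answer. In fact, if $V=L$, then the following are equivalent for every uncountable cardinal $\alpha$:
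\begin{itemize}
\item $\alpha$ is not $\Sigma_2$-admissible.
\item There is no minimal $\alpha$-degree.
\item Every nonzero $\alpha$-degree is the join of two smaller ones.
\end{itemize}
In particular, $L$ contains no minimal $\aleph_\omega$-degree and no minimal $\aleph_{\omega_1}$-degree.

The proof uses a fact about machines without parameters: a cell is reachable from a given input if and only if marking it makes no new subset of $\omega$ writable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A Turing machine with a tape of transfinite length $\alpha$ can be run with or without a time bound.
Without one, we get the $\alpha$-ITTMs studied by Rin \cite{Rin}, which extend the machines of \cite{HL}.
If $\alpha$ is admissible and also bounds the time, then by work of Koepke and Seyfferth \cite{KS} the computable sets are those of $\alpha$-recursion theory \cite{Sacks}.
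For both models, the basic problem is how the theory depends on $\alpha$.
One such dependence was analyzed by Carl, Rin and Schlicht \cite{CRS}.
An $\alpha$-ITTM without parameters may be unable to reach some of its cells.
They showed that this first happens when $\alpha$ is so large that some subset of $\omega$ is writable on a shorter tape, but not on the tape of length $\alpha$.
Here we relate reachability to subsets of $\omega$ for the time-bounded machines, and use this to settle a question about their degrees.

Much of classical degree theory is known to be independent of $\alpha$.
For example, the Friedberg--Muchnik theorem \cite{SS} and the density theorem \cite{ShoreDense} hold for all admissible ordinals.
The \emph{minimal $\alpha$-degree problem} asks whether this is also true of Spector's theorem \cite{Spector} that there is a minimal nonzero degree (see \cite{ChongBook, CF, Sacks}).
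MacIntyre \cite{Mac} constructed minimal $\alpha$-degrees for countable admissible $\alpha$.
Shore \cite{Shore} did so for all $\Sigma_2$-admissible $\alpha$, and Maass \cite{Maass} for all $\alpha$ whose $\Sigma_2$-cofinality is at least their $\Sigma_2$-projectum.
None of these results applies to $\aleph_\omega$ in $L$.
Restrictions on a possible minimal degree were obtained by Chong, beginning with \cite{Chong79}.
To our knowledge, the problem has remained open, both in this case and in general.
The next theorem solves it negatively and decides it for every cardinal of $L$.

\begin{thm}\label{main}
Assume $V=L$. The following conditions are equivalent for every uncountable cardinal $\alpha$:
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{m1} $\alpha$ is not $\Sigma_2$-admissible.
\item\label{m2} Every $G\subseteq\alpha$ that is not $\alpha$-recursive is the symmetric difference of two $1$-generic sets $H,H'\leq_\alpha G$.
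\item\label{m3} Every nonzero $\alpha$-degree is the join of two strictly smaller $\alpha$-degrees.
\item\label{m4} There is no minimal $\alpha$-degree.
\end{enumerate}
They hold for $\alpha=\aleph_\omega$ and for $\alpha=\aleph_{\omega_1}$.
\end{thm}

\noindent
The implication from \ref{m4} to \ref{m1} is Shore's theorem.
Some hypothesis such as $V=L$ is needed, since MacIntyre's theorem applies to $\aleph_\omega^L$ once this ordinal is made countable.

The main step is the implication from \ref{m1} to \ref{m2}.
We prove it in a stronger form, which also restricts the sets of minimal degree at cardinals where such sets exist.

\begin{thm}\label{general}
Assume $V=L$ and let $\alpha$ be an uncountable cardinal.
Suppose that $G\subseteq\alpha$ is not $\alpha$-recursive and $(L_\alpha,\in,G)$ is not $\Sigma_2$-admissible.
Then $G$ is the symmetric difference of two $1$-generic sets $H,H'\leq_\alpha G$.
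\end{thm}

The idea is as follows.
We split the genericity requirements into $\rho=\cof(\alpha)$ blocks and build one candidate for $H$ for each function $o\colon\rho\to\omega$.
The strategy for block $\nu$ sorts the candidates into classes according to $o(\nu)$.
It holds the $n$th class fixed until the $n$th $\Sigma_1$-statement about $G$ and the current state is seen to be true, and then releases this class to the later blocks.
If a requirement can be met for a class that is still held, we meet it and start again.
If some released class has nothing left to meet, it satisfies the whole block.
Otherwise, the true $\Sigma_1$-statements can be enumerated without an oracle.
Our result on reachability then shows that a longer initial segment of $G$ can be computed from the current one, and this cannot go on forever.
Finally, the sequence of successful classes is $\alpha$-finite, so it can be used as a parameter to select the right candidate.

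Three ingredients are taken from earlier work.
Excluding minimality by computing a $1$-generic set is a classical method (cf.\ Jockusch and Posner \cite{JP}).
Noneffective sequences of length $\cof(\alpha)$ are used as parameters in Friedman's work on $\aleph_{\omega_1}$-degrees \cite{Friedman}.
The proof of Lemma \ref{rigid} is a standard argument from the fine structure theory initiated by Jensen \cite{Jensen}.

The paper is organized as follows.
Section \ref{setting} fixes the terminology.
Section \ref{reach} characterizes reachability.
Theorem \ref{general} is proved in Sections \ref{requirements}--\ref{verification}, and Theorem \ref{main} is derived from it in Section \ref{degrees}.

We assume familiarity with admissible sets and the basic theory of $L$, as in \cite[Chapters I and II]{Devlin}.
No results on $\alpha$-degrees are needed for Theorem \ref{general}.

\subsection{The setting}\label{setting}

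Let $\alpha>\omega$ be admissible.
The elements of $L_\alpha$ are called \emph{$\alpha$-finite}.
A subset of $L_\alpha$ is \emph{$\alpha$-r.e.} if it is $\Sigma_1$-definable over $L_\alpha$ with parameters, and \emph{$\alpha$-recursive} if its complement is $\alpha$-r.e.\ as well.
To say that one object is \emph{computed} from others means that it is obtained by applying a fixed partial function with $\alpha$-r.e.\ graph.
We will point out when no parameters are allowed.

For $G\subseteq\alpha$, the structure $(L_\alpha,\in,G)$ is \emph{$\Sigma_2$-admissible} if no cofinal function from an ordinal $\gamma<\alpha$ to $\alpha$ is $\Sigma_2$-definable over it with parameters.
The ordinal $\alpha$ is $\Sigma_2$-admissible if this holds for $G=\emptyset$.\footnote{Such ordinals are called $\Sigma_2$-regular in \cite{CRS}.}

A \emph{string} is an $\alpha$-finite function $w\colon\gamma\to 2$, where $\gamma=|w|$ is an ordinal.
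Every string counts as an initial segment and as an extension of itself.
We identify subsets of $\alpha$ with their characteristic functions, and write $w\subset G$ if $w=G\res|w|$.
All sets $G$ considered below have the property that $G\res\gamma$ is $\alpha$-finite for all $\gamma<\alpha$.
For such sets, the usual definitions \cite{Sacks} take the following form.
A set $X\subseteq L_\alpha$ is \emph{$\alpha$-r.e.\ in $G$} if there is an $\alpha$-r.e.\ set $W$ with
\[ x\in X\iff \exists w\subset G\ \ (x,w)\in W. \]
We write $H\leq_\alpha G$ if the set of strings $w\subset H$ is $\alpha$-r.e.\ in $G$.
The equivalence classes of this preorder are the \emph{$\alpha$-degrees}.
They form an upper semilattice whose least element $\mathbf 0$ consists of the $\alpha$-recursive sets.
A degree is \emph{minimal} if $\mathbf 0$ is the only degree strictly below it.
The set $G$ is \emph{hyperregular} if every function from an $\alpha$-finite set to $\alpha$ whose graph is $\alpha$-r.e.\ in $G$ is bounded in $\alpha$.

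A string $w$ \emph{decides} a set $V$ of strings if some initial segment of $w$ is in $V$, or no extension of $w$ is in $V$.
This property passes to extensions of $w$.
A set $H\subseteq\alpha$ is \emph{$1$-generic} if every $\alpha$-r.e.\ set of strings is decided by some $w\subset H$.

\section{Reachability and writable subsets of $\omega$}\label{reach}

In this section, $\alpha>\omega$ is any admissible ordinal.
We study computations from a single input, without further parameters.

\begin{defi}
Let $e,x\in L_\alpha$.
\begin{enumerate}[label=(\alph*)]
\item $x$ is \emph{reachable from $e$} if $\{x\}$ is $\Sigma_1$-definable over $L_\alpha$ with $e$ as the only parameter.
If $x\subseteq\omega$, we also say that $x$ is \emph{writable from $e$}.
\item $X_e$ is the set of all $x$ that are reachable from $e$.
\item $\Th(e)\subseteq\omega$ is the set of G\"odel numbers of $\Sigma_1$-formulas $\psi$ with $L_\alpha\models\psi(e)$.
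\end{enumerate}
\end{defi}

\noindent
The terminology is adapted from \cite{Rin, CRS}.
One can think of a reachable ordinal as a cell on which some program with input $e$ halts before time $\alpha$, and of $\Th(e)$ as the halting problem for this input.
Reachability is clearly transitive.

We recall some standard facts (see \cite[Chapter II]{Devlin}).
There is a $\Sigma_1$-formula $\theta$ without parameters that defines a $\Sigma_1$-Skolem function $h$ for $L_\alpha$.
Thus $h$ is a partial function on $\omega\times L_\alpha$ and
\[ X_e=\{h(m,e)\mid m\in\omega,\ h(m,e)\text{ is defined}\}\prec_{\Sigma_1}L_\alpha .\]
By condensation, the transitive collapse of $X_e$ is $L_\beta$ for some limit ordinal $\beta>\omega$.
Moreover, the canonical wellorder $<_L$ has a uniform $\Sigma_1$-definition over all such levels.

\begin{lem}\label{diagonal}
$\Th(e)$ is not writable from $e$.
\end{lem}
\begin{proof}
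Let $\langle\psi_k\mid k\in\omega\rangle$ be a recursive list of the $\Sigma_1$-formulas in two variables.
If $\Th(e)$ were writable from $e$, then $\{k\mid L_\alpha\not\models\psi_k(k,e)\}$ would equal $\{k\mid L_\alpha\models\psi_l(k,e)\}$ for some $l$.
This fails at $k=l$.
\end{proof}

\begin{lem}\label{rigid}
Let $L_\beta$ be the transitive collapse of $X_e$.
Then every $\Sigma_1$-elementary map $j\colon L_\beta\to L_\beta$ is the identity.
\end{lem}
\begin{proof}
Let $\bar h$ be the partial function defined by $\theta$ over $L_\beta$.
Call $p\in L_\beta$ a \emph{generator} if every element of $L_\beta$ has the form $\bar h(m,p)$ with $m\in\omega$.
The image of $e$ under the collapse is a generator.
Since reachability is transitive, $r$ is a generator whenever some $\bar h(m,r)$ is one.

Let $p$ be the $<_L$-least generator.
Since $j$ preserves the wellorder $<_L$, we have $p\leq_L j(p)$.
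If $p<_Lj(p)$, then $p$ witnesses that
\[ L_\beta\models\exists r\ \exists m\in\omega\ \bigl(r<_Lj(p)\wedge \theta(m,r,j(p))\bigr). \]
By $\Sigma_1$-elementarity, $p=\bar h(m,r)$ for some $m\in\omega$ and $r<_Lp$.
Then $r$ is a generator, contrary to the choice of $p$.
Hence $j(p)=p$, and so $j$ fixes every $\bar h(m,p)$.
\end{proof}

The next result shows that the reachability of an arbitrary set is determined by subsets of $\omega$.
It will allow us to pass on a long string by means of only countably many signals.

\begin{prop}\label{reachability}
The following statements are equivalent for all $e,x\in L_\alpha$:
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{r1} $x$ is reachable from $e$.
\item\label{r2} Every subset of $\omega$ that is writable from $(e,x)$ is writable from $e$.
\item\label{r3} $\Th((e,x))$ is a $\Sigma_1$-definable subset of $L_\alpha$, with $e$ as the only parameter.
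\end{enumerate}
\end{prop}
\begin{proof}
If $x=h(m,e)$, then we can replace $x$ by its definition in any $\Sigma_1$-formula.
Since $\Sigma_1$-satisfaction is $\Sigma_1$-definable, \ref{r1} implies both \ref{r2} and \ref{r3}.

Now assume that \ref{r1} fails, so that $X_e\subsetneq X_{(e,x)}$.
Let $L_\beta$ and $L_\gamma$ be the transitive collapses of these two sets.
The inclusion induces a $\Sigma_1$-elementary map $j\colon L_\beta\to L_\gamma$ that is not surjective.
Thus $\beta\leq\gamma$, and $\beta\neq\gamma$ by Lemma \ref{rigid}.

Take any $a\subseteq\omega$ that is $\Sigma_1$-definable over $L_\alpha$ from $e$.
Since $X_e\prec_{\Sigma_1}L_\alpha$, the set $a$ is definable over $L_\beta$, so $a\in L_{\beta+1}\subseteq L_\gamma$.
The collapse does not move subsets of $\omega$, so $a\in X_{(e,x)}$.
We have shown that every such $a$ is writable from $(e,x)$.

This applies to $a=\Th(e)$, so \ref{r2} fails by Lemma \ref{diagonal}.
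If \ref{r3} were true, it would also apply to $a=\Th((e,x))$, contradicting Lemma \ref{diagonal}.
\end{proof}

\section{Generic sets and minimal degrees}

From now on, we assume that $V=L$ and that $\alpha$ is an uncountable cardinal.
Then $L_\alpha=H_\alpha$, so every subset of an $\alpha$-finite set is $\alpha$-finite.
Likewise, $L_\kappa=H_\kappa\prec_{\Sigma_1}L_\alpha$ for all uncountable cardinals $\kappa<\alpha$.

In Sections \ref{requirements}--\ref{verification}, we fix $G$ as in Theorem \ref{general}.
Since $(L_\alpha,\in,G)$ is not $\Sigma_2$-admissible, $\alpha$ is singular.
In particular, it is a limit cardinal.

\subsection{The requirements}\label{requirements}

Fix a list $\langle W_p\mid p<\alpha\rangle$ of the $\alpha$-r.e.\ sets of strings such that the relation $v\in W_p$ is $\Sigma_1$ without parameters.
We arrange that each set has both an even and an odd index.
For $p<t<\alpha$, let $W_{p,t}$ be the set of strings $v\in L_t$ for which $v\in W_p$ is witnessed in $L_t$.
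Let $W_{p,t}=\emptyset$ for $t\leq p$.

For a string $v$, let $v+G$ be the bitwise sum of $v$ and $G\res|v|$ modulo $2$.
Define
\[ V_{p,t}=\begin{cases} W_{p,t} & \text{if $p$ is even,}\\ \{v+G\mid v\in W_{p,t}\} & \text{if $p$ is odd,}\end{cases}
\qquad\qquad V_p=\bigcup_{t<\alpha}V_{p,t}. \]
The set $V_{p,t}$ consists of strings of length less than $t$ and is computed from $p$ and $G\res t$.
For odd $p$, a string $w$ has an extension (an initial segment) in $V_{p,t}$ if and only if $w+G$ has one in $W_{p,t}$.
Hence we have the following.
\begin{enumerate}[label=$(*)$]
\item Whether $w$ has an extension (an initial segment) in $V_{p,t}$ is computed without parameters from $p$, $t$, $w$ and $G\res|w|$.
\end{enumerate}

Call a set $C$ of strings \emph{adequate} if it is linearly ordered by extension, it is $\alpha$-r.e.\ in $G$, and each $V_p$ is decided by some element of $C$.

\begin{lem}\label{adequate}
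If there is an adequate set, then $G$ is the symmetric difference of two $1$-generic sets $H,H'\leq_\alpha G$.
\end{lem}
\begin{proof}
Let $C$ be adequate and $H=\bigcup C$.
For each $\gamma<\alpha$, the set of all strings of length at least $\gamma$ is some $V_p$, and no shorter string decides it.
Thus $H$ has domain $\alpha$.
Let $H'$ be the symmetric difference of $H$ and $G$.
Since $C$ is $\alpha$-r.e.\ in $G$, we have $H,H'\leq_\alpha G$.
The even indices show that $H$ is $1$-generic.
If $p$ is odd and $w\in C$ decides $V_p$, then $w+G\subset H'$ decides $W_p$.
So $H'$ is $1$-generic as well.
\end{proof}

It thus suffices to find an adequate set.
We first dispose of an easy case.

\begin{lem}\label{nonhyper}
If $G$ is not hyperregular, then there is an adequate set.
\end{lem}
\begin{proof}
We define strings $w_p$ for $p<\alpha$, starting with $w_0=\emptyset$ and taking unions at limits.
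If $w_p$ has no extension in $V_p$, let $w_{p+1}=w_p$.
Otherwise, take the least $t$ such that $w_p$ has an extension in $V_{p,t}$, and let $w_{p+1}$ be the $<_L$-least such extension.
In both cases, $w_{p+1}$ decides $V_p$.

Let $\kappa<\alpha$ be an infinite cardinal.
If $p<\kappa^+$ and $w_p\in L_{\kappa^+}$, then also $w_p+G\in L_{\kappa^+}$.
As $L_{\kappa^+}\prec_{\Sigma_1}L_\alpha$, the least $t$ as above is below $\kappa^+$ if it exists.
By induction and the regularity of $\kappa^+$, we thus have $w_p\in L_{\kappa^+}$ for all $p<\kappa^+$.
In particular, the recursion is well-defined.
Let $w_p[t]$ be the result of the same recursion when only the sets $V_{p',t'}$ with $t'\leq t$ are searched.
Then $w_p[t]$ is computed from $p$ and $G\res t$, and $w_p[t]=w_p$ whenever $p<\kappa^+\leq t$.

Take an $\alpha$-finite set $d$ and an unbounded function $f\colon d\to\alpha$ whose graph is $\alpha$-r.e.\ in $G$.
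Choose $i\colon d\to d$ such that $f(i(x))\geq\max(|f(x)|,\omega)^+$ for all $x\in d$.
Since $i$ is $\alpha$-finite, the set
\[ \{w_{f(x)}\mid x\in d\}=\{w_{f(x)}[f(i(x))]\mid x\in d\} \]
is $\alpha$-r.e.\ in $G$.
It is therefore adequate.
\end{proof}

For the rest of the proof of Theorem \ref{general}, we assume that $G$ is hyperregular.
Let $\rho=\cof(\alpha)<\alpha$.
The next lemma provides the blocks of requirements.

\begin{lem}\label{blocks}
There are ordinals $b_\nu(t)\leq t$ for $\nu<\rho$ and $t<\alpha$ such that:
\begin{enumerate}[label={\upshape(\arabic*)}]
\item $b_\nu(t)$ is computed from $\nu$ and $G\res t$.
\item For each $\nu$, $b_\nu(t)$ has a constant value $b_\nu$ for all sufficiently large $t<\alpha$.
\item $\sup_{\nu<\rho}b_\nu=\alpha$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a cofinal function $f\colon\gamma\to\alpha$ with $\gamma<\alpha$ that is $\Sigma_2$-definable over $(L_\alpha,\in,G)$.
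Every function from $\rho$ to $\gamma$ is $\alpha$-finite, so by composing with a suitable one we can assume that $\gamma=\rho$.
Write
\[ f(\nu)=y\iff\exists a\in L_\alpha\ \forall c\in L_\alpha\ \chi(\nu,y,a,c,q), \]
where $\chi$ is $\Delta_0$ in the predicate $G$.
Fix $t_0<\alpha$ with $\rho,q\in L_{t_0}$ and let $b_\nu(t)=0$ for $t<t_0$.
For $t\geq t_0$, let $b_\nu(t)$ be the least $p\leq t$ with
\[ \exists y,a\in L_p\ \forall c\in L_t\ \chi(\nu,y,a,c,q), \]
and let $b_\nu(t)=t$ if there is no such $p$.
Then (1) holds.

Let $b_\nu$ be least such that $L_{b_\nu}$ contains $f(\nu)$ and a witness $a$ for this value.
Then $b_\nu>f(\nu)$, so (3) holds.
Moreover, $b_\nu$ is a successor ordinal $p+1$.
For all $y,a\in L_p$, there is a least $t\geq\max(t_0,p)$ such that $\chi(\nu,y,a,c,q)$ fails for some $c\in L_t$.
These ordinals are bounded in $\alpha$ by hyperregularity, and (2) follows.
\end{proof}

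\subsection{The construction}\label{construction}

Let $O$ be the set of all functions $o\colon\rho\to\omega$.
A \emph{node} is a function $s\colon\nu\to\omega$ with $\nu=|s|<\rho$.
Since $2^\rho=\rho^+<\alpha$, both $O$ and the set of nodes are $\alpha$-finite.

At each stage $t<\alpha$, we will define strings $w_o^t$ of length at most $t$ for all $o\in O$.
Once stage $u$ is complete, we associate with each node $s$ its \emph{input}
\[ e(s,u)=\bigl(s,\ b_{|s|}(u),\ G\res u,\ \langle w^u_o\mid o\in O\rangle\bigr). \]

Let $\langle\varphi_n\mid n\in\omega\rangle$ be a recursive list of the $\Sigma_1$-formulas with one free variable in the language of $(L_\alpha,\in,G)$.
Recall that $\theta$ defines the Skolem function $h$ for $L_\alpha$; it does not mention $G$.
Fix a recursive map $m\mapsto m^*$ on $\omega$ such that $\varphi_{m^*}(e)$ says that $h(m,e)$ is defined and is a string $y\subset G$.

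\begin{defi}\label{TRY}
Let $e=e(s,u)$ and $u<t<\alpha$.
\begin{enumerate}[label=(\alph*)]
\item $T_t(e)$ is the set of $n\in\omega$ such that $e\in L_t$ and $(L_t,\in,G\cap t)\models\varphi_n(e)$.
\item $R_t(e)$ is the set of $n\in\omega$ for which there are $o\in O$, $p<b_{|s|}(u)$ and a string $v$ such that
\begin{itemize}
\item $o$ extends $s^\frown n$,
\item no initial segment of $w^u_o$ is in $V_{p,u}$, and
\item $v$ extends $w^u_o$ and $v\in V_{p,t}$.
\end{itemize}
We then call $(o,p,v)$ a \emph{witness} for $n\in R_t(e)$.
\item $Y_t(e)$ is the set of strings $y$ such that $e,y\in L_t$ and $L_t\models\theta(m,e,y)$ for some $m\in\omega$ with $m^*\in R_t(e)$.
\end{enumerate}
These sets increase with $t$.
Let $T(e)=\bigcup_tT_t(e)$ and $R(e)=\bigcup_tR_t(e)$.
\end{defi}

\noindent
Thus $T_t(e)$ lists the statements that are known to be true at stage $t$, while $R_t(e)$ lists the classes in which a new requirement could be met by extending the strings from stage $u$.
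If we read $R_t(e)$ as a guess for $T_t(e)$, then $Y_t(e)$ consists of the resulting guesses for initial segments of $G$.
The following properties are immediate, the first one by $(*)$.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $R_t(e)$ and $Y_t(e)$ are computed from $e$ and $t$ without parameters, and in particular without an oracle for $G$.
Hence $R(e)$ is $\Sigma_1$-definable over $L_\alpha$ with $e$ as the only parameter.
\item\label{P2} All $y\in Y_t(e)$ have length less than $t$.
If $R_t(e)\subseteq T_t(e)$, then they all satisfy $y\subset G$.
\end{enumerate}

We now describe stage $t$.
Each node will either be \emph{reset} or \emph{wait} at this stage.
A node $s$ can only wait if there is a largest stage $u<t$ at which it was reset; we then call $e(s,u)$ its \emph{current input}.
We proceed by recursion on the length of $s$.
Call $s$ \emph{accessible} at stage $t$ if for every $\nu<|s|$, the node $s\res\nu$ waits at stage $t$ and its current input $e'$ satisfies $s(\nu)\in T_t(e')$.
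In particular, the empty node is always accessible.

\begin{enumerate}[label=\emph{Case \arabic*.}, start=0, leftmargin=*]
\item We reset $s$ if it is not accessible, or there is no largest stage $u<t$ at which it was reset, or this stage $u$ exists and $b_{|s|}(t)\neq b_{|s|}(u)$.
\end{enumerate}
If Case 0 does not apply, let $e=e(s,u)$ be the current input of $s$ and take the first of the following cases that applies.
\begin{enumerate}[label=\emph{Case \arabic*.}, leftmargin=*]
\item $R_t(e)\not\subseteq T_t(e)$.
Take the least $n\in R_t(e)\setminus T_t(e)$ and the $<_L$-least witness $(o,p,v)$ for $n\in R_t(e)$.
Let $w^t_o=v$ and reset $s$.
We say that $s$ \emph{acts} on $o$ for $p$.
\item $\sup\{|y|\mid y\in Y_t(e)\}=t$.
Reset $s$.
\item Otherwise, $s$ waits.
\end{enumerate}
If no node acts on $o$ at stage $t$, let $w^t_o=\bigcup_{t'<t}w_o^{t'}$.
This completes stage $t$.

By Case 0, the set of stages at which a given node is reset contains $0$ and is closed in $\alpha$.

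\begin{lem}\label{welldefined}\hfill
\begin{enumerate}[label={\upshape(\arabic*)}]
\item At each stage, at most one node acts on a given $o\in O$.
\item For all $t'\leq t$, we have $w_o^{t'}\subseteq w_o^t$ and $|w^t_o|\leq t$.
\item A node acts on a given $o$ for a given $p$ at most once.
\item The construction up to and including stage $t$ is computed from $G\res t$.
\end{enumerate}
\end{lem}
\begin{proof}
A node that acts on $o$ is an initial segment of $o$.
It does not wait, so none of its proper extensions is accessible.
This shows (1).

We prove (2) by induction on $t$.
We can assume that some node $s$ acts on $o$ at stage $t$.
Let $u$, $e$, $n$ and $v$ be as in Case 1.
Then $|v|<t$ and $w_o^u\subseteq v$, so it suffices to show that no node acts on $o$ at a stage $t'$ with $u<t'<t$.
Suppose that $r$ does.
At stage $t'$, the node $s$ waits with current input $e$.
It is thus accessible, so all its initial segments wait.
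Since both $r$ and $s^\frown n$ are initial segments of $o$, it follows that $r$ extends $s^\frown n$.
But $r$ is accessible at stage $t'$, so $n\in T_{t'}(e)\subseteq T_t(e)$.
This contradicts the choice of $n$.

For (3), suppose that $s$ acts on $o$ for $p$ at stage $t$.
Any later current input of $s$ has the form $e(s,u)$ with $u\geq t$.
Then $w_o^t$ is an initial segment of $w^u_o$ in $V_{p,u}$, so $o$ and $p$ cannot again occur together in a witness.

For (4), note that stage $t$ only involves searches through $\alpha$-finite sets that are computed from $G\res t$ and the previous stages.
Thus the claim follows by $\Sigma_1$-recursion in $L_\alpha$, with the string $G\res t$ as an argument.
\end{proof}

\subsection{The verification}\label{verification}

Call a node \emph{permanent} if it is accessible at all sufficiently large stages $t<\alpha$.
The next lemma is the only place where we use that $G$ is not $\alpha$-recursive.

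\begin{lem}\label{lastreset}
For every permanent node $s$, there is a last stage at which $s$ is reset.
\end{lem}
\begin{proof}
Let $\nu=|s|$.
Fix $t_0<\alpha$ such that for all $t\geq t_0$, the node $s$ is accessible at stage $t$ and $b_\nu(t)=b_\nu$.

We first show that the stages at which $s$ acts are bounded in $\alpha$.
Let $Z$ be the set of pairs $(o,p)$ such that $s$ acts on $o$ for $p$ at some stage $t\geq t_0$.
Since Case 0 does not apply at such a stage, we have $p<b_\nu(t)=b_\nu$.
Thus $Z\subseteq O\times b_\nu$, so $Z$ is $\alpha$-finite.
By Lemma \ref{welldefined}, each pair in $Z$ determines a unique such stage, and the graph of the resulting function is $\alpha$-r.e.\ in $G$.
Since $G$ is hyperregular, there is some $t_1$ with $t_0\leq t_1<\alpha$ such that $s$ acts at no stage $t\geq t_1$.

Now assume that the lemma fails.
Then the stages $u\geq t_1$ at which $s$ is reset form a closed unbounded subset $U$ of $\alpha$.
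Take $u\in U$, let $t$ be the next element of $U$ and let $e=e(s,u)$.
Neither Case 0 nor Case 1 applies to $s$ at stage $t$, so Case 2 does.
At all stages strictly between $u$ and $t$, Case 3 applies.
Hence $t$ is the least ordinal above $u$ with $\sup\{|y|\mid y\in Y_t(e)\}=t$.
Moreover $R_t(e)\subseteq T_t(e)$, so \ref{P2} yields
\[ G\res t=\bigcup Y_t(e). \]
By Lemma \ref{welldefined}, $e$ is computed from $G\res u$.
By \ref{P1}, we can then compute $t$ and $G\res t$ from $e$.
So there is a partial function $N$ with $\alpha$-r.e.\ graph such that $N(G\res u)=G\res t$ for all consecutive elements $u<t$ of $U$.

Start with the parameter $G\res\min(U)$, apply $N$ at successor steps and take unions at limits.
This is a $\Sigma_1$-recursion in $L_\alpha$.
Since $U$ is closed and unbounded, it lists precisely the strings $G\res u$ with $u\in U$.
Hence $G$ is $\alpha$-recursive, contrary to our assumption.
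\end{proof}

We now apply Proposition \ref{reachability}.

\begin{lem}\label{strict}
Suppose that $u$ is the last stage at which a node $s$ is reset, and let $e=e(s,u)$.
Then $R(e)\subsetneq T(e)$.
\end{lem}
\begin{proof}
At all stages $t>u$, Case 3 applies to $s$ with current input $e$.
Since Case 1 fails at these stages, $R(e)\subseteq T(e)$.
Assume towards a contradiction that $R(e)=T(e)$.
By \ref{P1}, the set $T(e)$ is then $\Sigma_1$-definable over $L_\alpha$ with $e$ as the only parameter.

We claim that if an ordinal $\gamma<\alpha$ is reachable from $e$, then so is $G\res\gamma$.
Fix $k\in\omega$ with $\gamma=h(k,e)$.
For any $\Sigma_1$-formula $\psi$ in the language of set theory, $L_\alpha\models\psi((e,G\res\gamma))$ is equivalent to
\[ (L_\alpha,\in,G)\models\exists z\ \exists y\ \bigl(\theta(k,e,z)\wedge y=G\res z\wedge\psi((e,y))\bigr). \]
This statement has the form $\varphi_n(e)$, where $n$ depends recursively on $\psi$.
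Thus $\Th((e,G\res\gamma))$ is many-one reducible to $T(e)$.
It is therefore $\Sigma_1$-definable over $L_\alpha$ with $e$ as the only parameter, and the claim follows from Proposition \ref{reachability}.

Let $F(\gamma)$ be the least $t>u$ such that $Y_t(e)$ contains a string of length $\gamma$, if there is such a $t$.
By \ref{P1}, the partial function $F$ is $\Sigma_1$-definable over $L_\alpha$ with $e$ as the only parameter.
Suppose that $\gamma$ is reachable from $e$.
By the claim, $G\res\gamma=h(m,e)$ for some $m\in\omega$.
Then $m^*\in T(e)=R(e)$, so $G\res\gamma\in Y_t(e)$ for all sufficiently large $t$.
Hence $F(\gamma)$ is defined.
It is again reachable from $e$, and $F(\gamma)>\gamma$ by \ref{P2}.

Since $G\res u$ is a component of $e$, the ordinal $\gamma_0=u$ is reachable from $e$.
So we can define $\gamma_{i+1}=F(\gamma_i)$ for all $i\in\omega$.
By admissibility, $t=\sup_{i\in\omega}\gamma_i<\alpha$.
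The set $Y_t(e)$ contains a string of length $\gamma_i$ for each $i\in\omega$, and hence $\sup\{|y|\mid y\in Y_t(e)\}=t$.
Thus $s$ does not wait at stage $t>u$, a contradiction.
\end{proof}

\begin{lem}\label{step}
For every permanent node $s$, there are $n\in\omega$ and $u<\alpha$ such that:
\begin{enumerate}[label={\upshape(\arabic*)}]
\item $s^\frown n$ is permanent.
\item $w_o^u$ decides $V_p$ for all $o\in O$ extending $s^\frown n$ and all $p<b_{|s|}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $u$ be the last stage at which $s$ is reset, as given by Lemma \ref{lastreset}, and let $e=e(s,u)$.
By Lemma \ref{strict}, there is some $n\in T(e)\setminus R(e)$.
At all sufficiently large stages $t$, the node $s$ is accessible and waits with current input $e$, and $n\in T_t(e)$.
This shows (1).

Since Case 0 never applies to $s$ after stage $u$, we have $b_{|s|}(u)=b_{|s|}$.
Take $o$ and $p$ as in (2).
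If $w^u_o$ had no initial segment in $V_p$, but had an extension $v\in V_p$, then $(o,p,v)$ would be a witness for $n\in R_t(e)$ for all sufficiently large $t$.
This contradicts the choice of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemmas \ref{adequate} and \ref{nonhyper}, it remains to find an adequate set when $G$ is hyperregular.
We define $o\colon\rho\to\omega$ by recursion so that $o\res\nu$ is permanent for all $\nu<\rho$.
The empty node is permanent.
Given $o\res\nu$, let $o(\nu)$ be the least $n$ as in Lemma \ref{step}.
If $\nu<\rho$ is a limit, then $o\res\nu$ is accessible whenever all its proper initial segments are.
Each of these is permanent and $\nu<\cof(\alpha)$, so $o\res\nu$ is permanent.

We do not claim that this recursion is effective.
However, its result $o$ is an element of $O$ and hence $\alpha$-finite.
Using $o$ as a parameter, Lemma \ref{welldefined} shows that
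\[ C=\{w^t_o\mid t<\alpha\} \]
is $\alpha$-r.e.\ in $G$ and linearly ordered by extension.
Every $p<\alpha$ is below $b_\nu$ for some $\nu<\rho$, so $V_p$ is decided by an element of $C$ by the choice of $o(\nu)$.
Thus $C$ is adequate.
\end{proof}

\subsection{Consequences for the degrees}\label{degrees}

For $H\subseteq\alpha$ and $i<2$, define $H_i\subseteq\alpha$ by $H_i(\xi)=H(2\cdot\xi+i)$.
We use the same notation for strings.
Clearly, the degree of $H$ is the join of the degrees of $H_0$ and $H_1$.
The next lemma is proved as in the classical case.

\begin{lem}\label{halves}
If $H$ is $1$-generic, then $H\not\leq_\alpha H_i$ for both $i<2$.
\end{lem}
\begin{proof}
Suppose that $W$ is $\alpha$-r.e.\ and that a string $x$ satisfies $x\subset H$ if and only if $(x,y)\in W$ for some $y\subset H_i$.
Let $V$ be the $\alpha$-r.e.\ set of strings $v$ for which there is a pair of strings $(x,y)\in W$ such that $y\subseteq v_i$ and $x$ is incompatible with $v$.
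No initial segment of $H$ is in $V$.
Hence some $w\subset H$ has no extension in $V$.

Take $\xi\geq|w|$ whose parity differs from that of $i$.
Choose $v\subset H$ with $|v|>\xi$ so long that $(H\res(\xi+1),y)\in W$ for some $y\subseteq v_i$.
Changing the bit of $v$ at $\xi$ does not affect $v_i$.
It thus yields an extension of $w$ in $V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If \ref{m1} holds, then no structure $(L_\alpha,\in,G)$ is $\Sigma_2$-admissible, so \ref{m2} follows from Theorem \ref{general}.

Assume \ref{m2} and take $G$, $H$ and $H'$ as stated there.
The degree of $G$ is the join of the degrees of $H_0$, $H_1$, $H'_0$ and $H'_1$.
By Lemma \ref{halves}, each of these is strictly below the degree of $G$.
Take a subfamily of least size that has the same join.
It has at least two members, and any one of them together with the join of the remaining ones witnesses \ref{m3}.

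Clearly \ref{m3} implies \ref{m4}.
By \cite{Shore}, there is a minimal $\alpha$-degree for every $\Sigma_2$-admissible $\alpha$, so \ref{m4} implies \ref{m1}.

Finally, let $\alpha=\aleph_\eta$ for a limit ordinal $\eta<\aleph_\eta$.
For $0<\nu<\eta$, we have $y=\aleph_\nu$ if and only if $y$ is an uncountable cardinal and the infinite cardinals of $L_y$ have order type $\nu$.
Hence the cofinal function $\nu\mapsto\aleph_\nu$ is $\Sigma_2$-definable over $L_\alpha$, and \ref{m1} holds.
This includes the cases $\eta=\omega$ and $\eta=\omega_1$.
\end{proof}

Recall that a degree $\mathbf b$ is a \emph{strong minimal cover} of a degree $\mathbf a<\mathbf b$ if every degree strictly below $\mathbf b$ is at most $\mathbf a$.
The next corollary is immediate from Theorem \ref{main}\,\ref{m3}.

\begin{cor}
Assume $V=L$ and let $\alpha$ be an uncountable cardinal that is not $\Sigma_2$-admissible.
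Then no $\alpha$-degree has a strong minimal cover.
Moreover, below every nonzero $\alpha$-degree there are two incomparable degrees and an infinite descending sequence of degrees.
\end{cor}

\section{Open questions}

We used that $\alpha$ is a cardinal at several points, most importantly to see that the sequence of successful classes is $\alpha$-finite.

\begin{qu}
Assume $V=L$. For which admissible ordinals $\alpha$ that are not cardinals is there a minimal $\alpha$-degree?
\end{qu}

Our argument excludes strong minimal covers, but not minimal covers of nonzero degrees.
The obstacle to relativizing it is the use of condensation in Proposition \ref{reachability}.

\begin{qu}
Assume $V=L$. Are the hyperregular $\aleph_\omega$-degrees densely ordered?
\end{qu}

Finally, one can ask for which tape lengths $\alpha$ there is, in $L$, a subset of $\alpha$ of minimal degree with respect to $\alpha$-ITTMs.

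\begin{thebibliography}{CRS20}

\bibitem[CRS20]{CRS}
Merlin Carl, Benjamin Rin, and Philipp Schlicht.
\newblock Reachability for infinite time Turing machines with long tapes.
\newblock {\em Log. Methods Comput. Sci.}, 16(2), Paper No.~2, 2020.

\bibitem[Cho79]{Chong79}
C.~T. Chong.
\newblock Generic sets and minimal $\alpha$-degrees.
\newblock {\em Trans. Amer. Math. Soc.}, 254:157--169, 1979.

\bibitem[Cho84]{ChongBook}
C.~T. Chong.
\newblock {\em Techniques of admissible recursion theory}, volume 1106 of {\em Lecture Notes in Math.}
\newblock Springer, Berlin, 1984.

\bibitem[CF99]{CF}
C.~T. Chong and Sy~D. Friedman.
\newblock Ordinal recursion theory.
\newblock In {\em Handbook of computability theory}, pages 277--299. North-Holland, Amsterdam, 1999.

\bibitem[Dev84]{Devlin}
Keith~J. Devlin.
\newblock {\em Constructibility}.
\newblock Springer, Berlin, 1984.

\bibitem[Fri81]{Friedman}
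Sy~D. Friedman.
\newblock Negative solutions to Post's problem, II.
\newblock {\em Ann. of Math. (2)}, 113:25--43, 1981.

\bibitem[HL00]{HL}
Joel~David Hamkins and Andy Lewis.
\newblock Infinite time Turing machines.
\newblock {\em J. Symbolic Logic}, 65(2):567--604, 2000.

\bibitem[Jen72]{Jensen}
Ronald~B. Jensen.
\newblock The fine structure of the constructible hierarchy.
\newblock {\em Ann. Math. Logic}, 4:229--308, 1972.

\bibitem[JP78]{JP}
Carl~G. Jockusch, Jr. and David~B. Posner.
\newblock Double jumps of minimal degrees.
\newblock {\em J. Symbolic Logic}, 43:715--724, 1978.

\bibitem[KS09]{KS}
Peter Koepke and Benjamin Seyfferth.
\newblock Ordinal machines and admissible recursion theory.
\newblock {\em Ann. Pure Appl. Logic}, 160:310--318, 2009.

\bibitem[Maa77]{Maass}
Wolfgang Maass.
\newblock On minimal pairs and minimal degrees in higher recursion theory.
\newblock {\em Arch. Math. Logik Grundlagenforsch.}, 18:169--186, 1977.

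\bibitem[Mac73]{Mac}
John~M. MacIntyre.
\newblock Minimal $\alpha$-recursion theoretic degrees.
\newblock {\em J. Symbolic Logic}, 38:18--28, 1973.

\bibitem[Rin14]{Rin}
Benjamin Rin.
\newblock The computational strengths of $\alpha$-tape infinite time Turing machines.
\newblock {\em Ann. Pure Appl. Logic}, 165(9):1501--1511, 2014.

\bibitem[Sac90]{Sacks}
Gerald~E. Sacks.
\newblock {\em Higher recursion theory}.
\newblock Springer, Berlin, 1990.

\bibitem[SS72]{SS}
Gerald~E. Sacks and Stephen~G. Simpson.
\newblock The $\alpha$-finite injury method.
\newblock {\em Ann. Math. Logic}, 4:343--367, 1972.

\bibitem[Sho72]{Shore}
Richard~A. Shore.
\newblock Minimal $\alpha$-degrees.
\newblock {\em Ann. Math. Logic}, 4:393--414, 1972.

\bibitem[Sho76]{ShoreDense}
Richard~A. Shore.
\newblock The recursively enumerable $\alpha$-degrees are dense.
\newblock {\em Ann. Math. Logic}, 9:123--155, 1976.

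\bibitem[Spe56]{Spector}
Clifford Spector.
\newblock On degrees of recursive unsolvability.
\newblock {\em Ann. of Math. (2)}, 64:581--592, 1956.

\end{thebibliography}

\end{document}
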